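\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{maincorollary*}{Main Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Ergodicity of conservation laws with polynomial flux]
{Ergodicity of multidimensional scalar conservation laws with polynomial flux and L\'evy noise}
\author{Claude}
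\date{Autonomous unpublished manuscript}
\keywords{Stochastic conservation law; L\'evy noise; invariant measure; doubling of variables; multidimensional Burgers equation; inviscid limit.}

\begin{document}

\begin{abstract}
We study a scalar conservation law on the torus $\T^d$, forced by a spatially smooth additive L\'evy noise. For Gaussian noise and a nondegenerate flux, Debussche and Vovelle proved that an invariant measure exists if the flux grows at most cubically, and that it is unique if the flux grows at most quadratically. No polynomial flux meets the first set of conditions when $d\ge3$, or the second when $d\ge2$. By doubling the variables with a kernel adapted to the flux, we prove existence and uniqueness for a class that contains their fluxes and every nondegenerate polynomial. This covers the multidimensional Burgers equation in every dimension. We also obtain moments of all orders, the one force--one solution principle, and the inviscid limit of the stationary solutions. For polynomial fluxes the convergence to equilibrium is uniform over all integrable data with a given mean.
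\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A randomly forced conservation law receives energy at a constant rate and, in the absence of viscosity, can lose it only through shocks. A basic question is whether the two effects balance in a unique statistically stationary state. In this paper we address it for the Cauchy problem
\begin{equation}\label{eq:main}
\begin{cases}
du(t,x)+\dv f(u(t,x))\,dt=\nu\Delta u(t,x)\,dt+dL(t,x), & x\in\T^d,\ t>s,\\
u(s,x)=u_0(x), & x\in\T^d,
\end{cases}
\end{equation}
on a probability space $(\Omega,\mathcal F,\PP)$. Here $\T^d=\R^d/\Z^d$, the flux $f$ maps $\R$ to $\R^d$, and $L$ is a L\'evy process, indexed by $t\in\R$, whose values are functions of zero spatial mean (the assumptions are listed in Section~\ref{sec:tech}). The viscosity $\nu$ ranges over $[0,1]$, and the case of main interest is $\nu=0$. The model example is the multidimensional Burgers flux
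\begin{equation}\label{eq:burgers}
f(u)=\Big(\frac{u^2}{2},\frac{u^3}{3},\dots,\frac{u^{d+1}}{d+1}\Big).
\end{equation}

The mean of the solution is conserved. We therefore fix $m\in\R$ and work in
\[
X_m=\Big\{w\in L^1(\T^d):\int_{\T^d}w\,dx=m\Big\}.
\]
Let $S^\nu_{s,t}u_0$ denote the solution of \eqref{eq:main} at time $t$; it is constructed in Proposition~\ref{prop:flow}.

\begin{defi}[Invariant measure]
A Borel probability measure $\mu$ on $X_m$ is invariant if $S^\nu_{0,t}w$ has law $\mu$ for every $t\ge0$ whenever $w$ has law $\mu$ and is independent of $L$.
\end{defi}

\begin{defi}[Global solution]
A family $(U(t))_{t\in\R}$ of $X_m$-valued random variables is a global solution if $U(t)=S^\nu_{s,t}U(s)$ almost surely for all $s\le t$. It is called tight if the laws of the $U(t)$ form a tight family on $X_m$.
\end{defi}

The \emph{one force--one solution principle} says that there is exactly one tight global solution, and that it attracts all other solutions.

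\subsection{One-Dimensional and Potential Flows}
E, Khanin, Mazel and Sinai \cite{EKMS} established this principle for the inviscid Burgers equation on the circle. Their proof uses the variational formula for the associated Hamilton--Jacobi equation. Iturriaga and Khanin \cite{IK} and Dirr and Souganidis \cite{DS} treated Hamilton--Jacobi equations in several dimensions. For one-dimensional viscous laws we mention Boritchev \cite{Bo}, whose estimates for strongly convex fluxes are uniform in the viscosity, and Martel and Reygner \cite{MR}. A scalar law in dimension $d\ge2$ has no Hamilton--Jacobi structure and no Ole\u{\i}nik inequality, so other methods are needed there.

\subsection{Multidimensional Stochastic Balance Laws}
Debussche and Vovelle proved well-posedness on the torus for Gaussian noise in \cite{DV10}, and studied the long-time behaviour in \cite{DV15}. The latter is the work closest to ours. It assumes the nondegeneracy condition
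\begin{equation}\label{eq:DV}
\sup_{\tau\in\R,\ |n|=1}\big|\{\xi\in\R:|\tau+n\cdot f'(\xi)|<r\}\big|\le Cr^b\qquad(0<r\le1)
\end{equation}
for some $b>0$. It shows that an invariant measure exists if $|f''(\xi)|\le C(1+|\xi|)$, and that it is unique if $f''$ is bounded. Chen and Pang \cite{CP} discuss extensions to degenerate parabolic-hyperbolic equations under growth restrictions of the same kind. Results with different dissipation mechanisms are available for Dirichlet problems with multiplicative noise \cite{DZZ} and for stochastic fluxes \cite{GS}.

The growth restrictions are severe in high dimension. A polynomial flux satisfies \eqref{eq:DV} only if $f_1'',\dots,f_d''$ are linearly independent, which forces its degree to be at least $d+1$. Thus, for the flux \eqref{eq:burgers}, the results of \cite{DV15} give neither uniqueness when $d\ge2$ nor existence when $d\ge3$. To our knowledge both questions have remained open.

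\subsection{Scope and Outline of the Paper}
We answer both questions for every nondegenerate polynomial flux, and for a larger class which includes the fluxes of \cite{DV15}.

The method starts from the work of Koley, Majee and Vallet \cite{KMV} on continuous dependence for equations with L\'evy noise. Following Kru\v{z}kov \cite{Kr} and Chen, Ding and Karlsen \cite{CDK}, they double the variables. They do so between two \emph{viscous} solutions driven by the same noise, estimate the It\^o--L\'evy remainder and the parabolic terms at that level, and choose the parameters of the kernel at the end. Applied to two copies of one solution, the same computation gives them a fractional BV bound on finite time intervals.

We keep this scheme and change the kernel. The usual kernel makes the convective terms cancel. Ours is a resolvent of the \emph{relative} transport of two levels of the solution, so the convective terms produce a coercive quantity. This gives bounds that do not deteriorate with time. On each dyadic range of values of $u$ we build the kernel in a norm fitted to the flux on that range, which is why the growth of $f''$ does no harm.

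Several other ingredients have precedents. The level-set description is the kinetic formulation of Lions, Perthame and Tadmor \cite{LPT}. Adding an artificial damping to the transport operator goes back to Bouchut and Desvillettes \cite{BD}, and a fractional damping is used in \cite{DV15}. Quadratic functionals of the kinetic function appear in \cite{GP,JLT}, and the anisotropic scaling of \eqref{eq:burgers} is exploited in \cite{SS}. Deriving uniqueness from periods of weak noise is a standard device, used for instance in \cite{DS,DV15}.

We ask for more spatial regularity of the noise than \cite{DV15} does, and we do not give a rate of convergence. We also need a condition on the flux at infinity, namely \ref{A3}, and we do not claim that it is necessary.

Section~\ref{sec:tech} contains the assumptions and the results. In Section~\ref{sec:apriori} we prove the two-point estimate and deduce moment bounds and compactness. The Main Theorem is proved in Section~\ref{sec:main} and the Main Corollary in Section~\ref{sec:cor}. The Appendix constructs the solutions.

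\section{Technical Framework and Statement of the Main Results}\label{sec:tech}

We write $\|\cdot\|_p$ for the norm of $L^p(\T^d)$, $|E|$ for the Lebesgue measure of a set $E$, and $\widehat w_k=\int w(x)e^{-2\pi ik\cdot x}dx$. The constant $C$ may change from line to line and never depends on $\nu$. We denote by $W_1$ the Wasserstein distance between probability measures on $L^1(\T^d)$. The space $H$ consists of the functions of zero mean in $H^\sigma(\T^d)$, for a fixed $\sigma>d/2+3$, so that $H\subset C^3(\T^d)$.

Let $J$ be a compact interval, and let $\|\cdot\|$ be a Hilbert norm on $\R^d$ with dual norm $\|\cdot\|_*$. We measure the nonlinearity of $f$ on $J$ by
\[
\omega_J(r)=\frac1{|J|}\sup_{\tau\in\R,\ n\ne0}\big|\{\xi\in J:|\tau+n\cdot f'(\xi)|\le r\|n\|\}\big|.
\]
A \emph{dyadic interval} is one of the form $J=\pm[R,2R]$ with $R\in\{1,2,4,\dots\}$. Our assumptions are the following.

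\begin{enumerate}
\renewcommand{\theenumi}{\textbf{A.\arabic{enumi}}}
\renewcommand{\labelenumi}{\theenumi}
\item\label{A1} $f\in C^2(\R;\R^d)$, and $|f'(\xi)|\le C(1+|\xi|)^q$ for some $q\ge0$.
\item\label{A2} For all $\tau\in\R$ and $n\ne0$, the set $\{\xi:\tau+n\cdot f'(\xi)=0\}$ has measure zero.
\item\label{A3} Each dyadic interval $J$ can be given a Hilbert norm $\|\cdot\|$, depending on $J$, such that
\[
\lim_{r\to0}\limsup_{R\to\infty}\omega_J(r)=0\qquad\text{and}\qquad\lim_{R\to\infty}R^{-2}\gamma_J=0,
\]
where
\[
\gamma_J=\frac{1+R\max_J\|f''\|_*}{\kappa_J},\qquad \kappa_J=\min_{|n|=1}\|n\|.
\]
\item\label{A4} $L$ is a centred two-sided L\'evy process in $H$, with $L(0)=0$ and finite moments of all orders.
\item\label{A5} $\PP\big(\sup_{0\le t\le T}\|L(t)\|_{C^2}\le\eta\big)>0$ for all $T,\eta>0$.
\end{enumerate}

\begin{rem}
Assumption \ref{A2} is the nondegeneracy condition of \cite{LPT}. It implies that $\omega_J(r)\to0$ as $r\to0$, for each fixed $J$ and each norm. Indeed, only a compact set of pairs $(\tau,n)$ with $\|n\|=1$ matters, and the measure of the sublevel set is upper semicontinuous in $(\tau,n,r)$. In \ref{A3}, one may think of $\gamma_J$ as the time that the flux needs to dissipate an oscillation of amplitude $R$. The noise needs a time of order $R^2$ to create one.
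\end{rem}

\begin{rem}
Assumption \ref{A5} follows from \ref{A4} if $L$ is Gaussian, or more generally if its L\'evy measure is symmetric. The Gaussian part stays in any given centred ball with positive probability. With positive probability there is no jump above a given size. The remaining jumps form a martingale of arbitrarily small variance, to which Doob's inequality applies. These three parts are independent. Assumption \ref{A5} also holds for centred kicks at Poisson times. No nondegeneracy of the noise is required.
\end{rem}

We call \eqref{eq:main} \emph{regular} if $\nu>0$, the datum is smooth, and the flux is smooth with bounded derivatives of every positive order. An \emph{approximating sequence} consists of regular fluxes $f_N$ and viscosities $\nu_N\in(0,1]$ such that $\nu_N\to\nu$, $f_N\to f$ in $C^2_{\rm loc}$, and the bound in \ref{A1} holds uniformly in $N$. Such sequences are obtained by truncating and mollifying $f'$. The next result is of a standard type, and we prove it in the Appendix.

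\begin{prop}\label{prop:flow}
Assume \ref{A1} and \ref{A4}. For $\nu\in[0,1]$ and $s\le t$ there are random maps $S^\nu_{s,t}$ on $L^1(\T^d)$, measurable with respect to the increments of $L$ on $[s,t]$, with the following properties.
\begin{itemize}
\item[(a)] For smooth $u_0$ and any approximating sequence, the regular solutions converge to $S^\nu_{s,t}u_0$ in $L^1(\Omega\times\T^d)$, locally uniformly in $t$.
\item[(b)] Almost surely, $S^\nu_{s,t}$ preserves the mean and is nonexpansive in $L^1$. Its law depends only on $\nu$ and $t-s$. For $s\le t\le t'$ we have $S^\nu_{t,t'}S^\nu_{s,t}=S^\nu_{s,t'}$ almost surely.
\item[(c)] For $u_0\in L^1$, the map $(\nu,t)\mapsto S^\nu_{s,t}u_0$ is continuous with values in $L^1(\Omega\times\T^d)$.
\item[(d)] For $p\ge2$ and $0\le t\le T$,
\[
\E\|S^\nu_{0,t}u_0\|_p^p\le C_{p,T}\big(1+\|u_0\|_p^p\big),\qquad \E\|S^\nu_{0,t}u_0\|_2^2\le\|u_0\|_2^2+Ct .
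\]
\end{itemize}
\end{prop}

For smooth data, (a) and the moment bounds allow passage to the limit in the weak formulation and in the stochastic entropy inequalities. Hence, for $\nu=0$ and under the hypotheses of \cite{DV10,DV15}, our solution is the unique solution constructed there.

\begin{maintheorem*}[One force--one solution]
Let \ref{A1}--\ref{A5} hold and let $m\in\R$.
\begin{itemize}
\item[(i)] For each $\nu\in[0,1]$ there is exactly one invariant measure $\mu_\nu$ on $X_m$. For every $p<\infty$,
\[
\sup_{\nu\in[0,1]}\int\|w\|_p^p\,\mu_\nu(dw)<\infty .
\]
\item[(ii)] For each $\nu\in[0,1]$ there is exactly one tight global solution $U_\nu$ in $X_m$, up to modification. The variable $U_\nu(t)$ has law $\mu_\nu$ and is a function of the increments of $L$ before time $t$. For every $u_0\in X_m$,
\begin{equation}\label{eq:attract}
\lim_{t-s\to\infty}\ \sup_{\nu\in[0,1]}\E\|S^\nu_{s,t}u_0-U_\nu(t)\|_1=0 .
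\end{equation}
\item[(iii)] The map $\nu\mapsto U_\nu(t)$ is continuous from $[0,1]$ to $L^1(\Omega\times\T^d)$. In particular $W_1(\mu_\nu,\mu_0)\to0$ as $\nu\to0$.
\item[(iv)] If $\gamma_J\le C/R$ for all dyadic intervals, then \eqref{eq:attract} holds uniformly in $u_0\in X_m$.
\end{itemize}
\end{maintheorem*}

The hypotheses on the flux can be checked in the cases of interest.

\begin{maincorollary*}[Polynomial fluxes]
Let \ref{A4} and \ref{A5} hold.
\begin{itemize}
\item[(a)] If $f$ is a polynomial and $f_1'',\dots,f_d''$ are linearly independent, then {\rm(i)--(iv)} hold. This applies to the Burgers flux \eqref{eq:burgers} for every $d\ge1$.
\item[(b)] If $f\in C^2$ satisfies \eqref{eq:DV} and $|f''(\xi)|=o(|\xi|^3)$ at infinity, then {\rm(i)--(iii)} hold.
\item[(c)] Let $f$ satisfy \ref{A1}. If $k\cdot f$ is affine for some $k\in\Z^d\setminus\{0\}$ with $\E|\widehat L_k(1)|^2>0$, then there is no invariant measure for $\nu=0$.
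\end{itemize}
\end{maincorollary*}

If polynomials with rational coefficients are linearly dependent over $\R$, they are so over $\Z$. For such fluxes, and a noise acting on every nonzero mode, the condition in (a) is therefore necessary and sufficient for the inviscid equation to have an invariant measure.

We close this section with the form of the It\^o--L\'evy formula that we use. By the L\'evy--It\^o decomposition \cite{PZ}, $L$ is the sum of a Wiener process $\sum_ig_iW_i$ and a compensated jump process with L\'evy measure $\Lambda$. Define a measure on $H\times[0,1]$ by
\[
\Pi(dh,d\theta)=\tfrac12\sum_i\delta_{(g_i,0)}(dh,d\theta)+(1-\theta)\,\Lambda(dh)\,d\theta .
\]
By \ref{A4}, $\int\|h\|_H^p\,d\Pi<\infty$ for all $p\ge2$. Let $u,v$ solve two regular problems with the same noise, and call their drifts $b_u,b_v$; thus $b_u=\nu\Delta u-\dv f(u)$. Let
\[
\Phi(u,v)=\iint\Psi(x-y,u(x),v(y))\,dx\,dy,
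\]
where $\Psi$ is $C^2$ in its last two variables, with derivatives of polynomial growth. It\^o's formula at fixed $(x,y)$ and Fubini's theorem give
\begin{equation}\label{eq:ito}
\E\,\Phi(u,v)\Big|_0^T=\E\int_0^T\Big\{D\Phi(u,v)[(b_u,b_v)]+\int D^2\Phi(u+\theta h,v+\theta h)[(h,h),(h,h)]\,d\Pi\Big\}dt .
\end{equation}
In all our applications the terms are integrable by the estimates \eqref{eq:energy} of the Appendix.

\section{A Priori Estimates}\label{sec:apriori}

In this section $u(t)=S^\nu_{0,t}u_0$. Fix a compact interval $J$, and let $J^*$ be the closed interval with the same centre and twice the length. Choose $\varphi\in C^1(\R)$ supported in $J$, equal to $1$ on the middle half of $J$, with $0\le\varphi\le1$ and $|\varphi'|\le8/|J|$. Put $\rho(a)=\int_{-\infty}^a\varphi$. For $w\in L^1(\T^d)$ define
\begin{gather*}
V_J(w)=\int_J|\{w>\xi\}|\,|\{w\le\xi\}|\,d\xi,\qquad
N_J(w)=\int\|h\|_\infty^2\,|\{w+\theta h\in J^*\}|\,d\Pi,\\
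Z_J(w)=\int_{\{|w|\ge\dist(0,J^*)\}}|w|\,dx .
\end{gather*}
Bounding the integrand of $V_J$ by $|\{w>\xi\}|$ for $\xi>0$, and by $|\{w\le\xi\}|$ for $\xi<0$, we see that $V_J\le Z_J$.

Next fix a Hilbert norm $\|\cdot\|$ on $\R^d$ and numbers $\eps,\lambda>0$. For $k\in\Z^d$ put
\begin{gather*}
c_k=\lambda+\eps\|k\|,\qquad
r_k=\sup_{\xi\in J}\int_J\frac{c_k\,d\zeta}{|c_k+2\pi ik\cdot(f'(\xi)-f'(\zeta))|},\\
\Theta=\frac1\lambda\Big(\frac1{|J|}+\frac{\max_J\|f''\|_*}{\eps}\Big).
\end{gather*}
Clearly $r_k\le|J|$. If $\eps\|k\|\ge\lambda$, then the integrand of $r_k$ is at most $\sqrt\eps$ wherever $|k\cdot(f'(\xi)-f'(\zeta))|>2\sqrt\eps\,\|k\|$. Therefore
\begin{equation}\label{eq:rk}
r_k\le|J|\big(\omega_J(2\sqrt\eps)+\sqrt\eps\big)\qquad\text{whenever }\eps\|k\|\ge\lambda .
\end{equation}

\begin{thm}[Two-point estimate]\label{thm:twopoint}
Assume \ref{A1} and \ref{A4}. Let $\varrho$ be a continuous even probability density on $\T^d$, and set
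\[
\mathcal O(w)=\frac12\iint\varrho(x-y)\,\big|\rho(w(x))-\rho(w(y))\big|^2\,dx\,dy,\qquad
r=\sup_{k\in\Z^d}(1-\widehat\varrho_k)\,r_k .
\]
There is a constant $C$, depending only on $d$, such that for all $u_0\in L^1(\T^d)$, $\nu\in[0,1]$ and $T>0$,
\begin{equation}\label{eq:twopoint}
\E\int_0^T\mathcal O(u)\,dt\le r\,\E\int_0^TV_J(u)\,dt+C|J|\Theta\Big(\E\int_0^TN_J(u)\,dt+|J|\,Z_J(u_0)\Big).
\end{equation}
\end{thm}

\begin{proof}
In Steps 1--4 the problem is regular.

\smallskip
\emph{Step 1: the functional.} Let $\sigma_n$ be the Fej\'er kernel on $\T^d$, and put $Q_k=\widehat{(\sigma_n)}_k(1-\widehat\varrho_k)$. Only finitely many $Q_k$ are nonzero, $0\le Q_k\le1-\widehat\varrho_k\le2$, and $Q_0=0$. The $Q_k$ are the Fourier coefficients of $\sigma_n-\sigma_n*\varrho$, whose $L^1$ norm is at most $2$. Define
\[
G_k(\xi,\zeta)=\frac1{c_k+8\pi^2\nu|k|^2+2\pi ik\cdot(f'(\xi)-f'(\zeta))}.
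\]
For $w\in L^1$, let $\chi(x,\xi)=\mathbf 1_{\{w(x)>\xi\}}$, with Fourier coefficients $\widehat\chi_k(\xi)$ in $x$. We use the functional
\[
F(w)=\sum_kQ_k\iint\varphi(\xi)\varphi(\zeta)\,G_k(\xi,\zeta)\,\widehat\chi_k(\xi)\overline{\widehat\chi_k(\zeta)}\,d\xi\,d\zeta .
\]
Writing $G_k$ as a Laplace integral, we find
\[
F(w)=\sum_kQ_k\int_0^\infty e^{-(c_k+8\pi^2\nu|k|^2)s}\Big|\int\varphi(\xi)e^{-2\pi isk\cdot f'(\xi)}\widehat\chi_k(\xi)\,d\xi\Big|^2ds .
\]
By Parseval's identity, $\sum_{k\ne0}\int_J|\widehat\chi_k|^2d\xi=V_J(w)$. Hence
\begin{equation}\label{eq:Fbound}
0\le F(w)\le\frac{2|J|}{\lambda}V_J(w)\le2|J|^2\Theta\,Z_J(w).
\end{equation}
In physical space, $F(w)=\iint\Psi(x-y,w(x),w(y))\,dx\,dy$, where
\[
\Psi(z,a,b)=\int_{-\infty}^a\int_{-\infty}^bK(z,\xi,\zeta)\,d\zeta\,d\xi,\qquad
K(z,\xi,\zeta)=\varphi(\xi)\varphi(\zeta)\sum_kQ_kG_k(\xi,\zeta)e^{-2\pi ik\cdot z}.
\]
The kernel $K$ is real, smooth in $z$, and $C^1$ in $(\xi,\zeta)$ with support in $J\times J$. It satisfies $K(-z,\zeta,\xi)=K(z,\xi,\zeta)$.

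\smallskip
\emph{Step 2: bounds on the kernel.} Let $P_t$ be the probability density on $\R^d$ with Fourier transform $e^{-t\|k\|}$. It is a linear image of the Poisson kernel. A linear change of variables gives
\[
\|e\cdot\nabla P_t\|_{L^1(\R^d)}\le C_d\,\|e\|_*/t\qquad(e\in\R^d),
\]
with $C_d$ independent of the norm. Let $M_s$ be the convolution, on $\T^d$, of the periodization of $P_{\eps s}$, the heat kernel at time $2\nu s$, and $\sigma_n-\sigma_n*\varrho$. Periodization does not increase $L^1$ norms, so
\[
\|M_s\|_1\le2,\qquad\|e\cdot\nabla M_s\|_1\le2C_d\,\|e\|_*/(\eps s).
\]
Moreover,
\[
K(z,\xi,\zeta)=\varphi(\xi)\varphi(\zeta)\int_0^\infty e^{-\lambda s}M_s\big(z+s(f'(\xi)-f'(\zeta))\big)\,ds .
\]
A derivative in $\xi$ falls either on $\varphi$ or on $M_s$. In the second case it produces $s\,f''(\xi)\cdot\nabla M_s$, and the factor $s$ cancels the singularity $1/s$. The same holds in $\zeta$. Thus
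\[
\|\partial_\xi K(\cdot,\xi,\zeta)\|_1+\|\partial_\zeta K(\cdot,\xi,\zeta)\|_1\le C\Theta\,\mathbf 1_J(\xi)\mathbf 1_J(\zeta).
\]
Now $\Psi_{aa}(z,a,b)=\int_{-\infty}^b\partial_\xi K(z,a,\zeta)\,d\zeta$ and $\Psi_{ab}(z,a,b)=\int_{-\infty}^b\partial_\zeta K(z,a,\zeta)\,d\zeta$. It follows that
\begin{equation}\label{eq:Psi}
\int_{\T^d}\sup_{b\in\R}\big(|\Psi_{aa}(z,a,b)|+|\Psi_{ab}(z,a,b)|\big)\,dz\le C|J|\Theta\,\mathbf 1_J(a).
\end{equation}

\smallskip
\emph{Step 3: doubling of variables.} We apply \eqref{eq:ito} with $v=u$, and from now on $\chi$ is built from $u(t)$. For $\psi\in C^1_c(\R)$ the chain rule gives
\[
\psi(u)\,b_u=-\dv\int\psi f'\chi\,d\xi+\nu\Delta\int\psi\chi\,d\xi-\nu\psi'(u)|\nabla u|^2 .
\]
Use this identity in each of the two variables. The first two terms multiply $\widehat\chi_k(\xi)\overline{\widehat\chi_k(\zeta)}$ by
\[
-2\pi ik\cdot(f'(\xi)-f'(\zeta))-8\pi^2\nu|k|^2=c_k-1/G_k(\xi,\zeta).
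\]
By the symmetry of $K$, we obtain
\[
\E F(u(T))-F(u_0)=\E\int_0^T\big(-\mathcal A_1+\mathcal A_2+\mathcal A_3+\mathcal A_4\big)\,dt,
\]
where
\begin{align*}
\mathcal A_1&=\sum_kQ_k\,\big|\widehat{\rho(u)}_k\big|^2,\\
\mathcal A_2&=\sum_kQ_k\iint\varphi(\xi)\varphi(\zeta)\,c_kG_k(\xi,\zeta)\,\widehat\chi_k(\xi)\overline{\widehat\chi_k(\zeta)}\,d\xi\,d\zeta,\\
\mathcal A_3&=-2\nu\iint\Psi_{aa}(x-y,u(x),u(y))\,|\nabla u(x)|^2\,dx\,dy,\\
\mathcal A_4&=2\int\!\!\iint\big(\Psi_{aa}\,h(x)^2+\Psi_{ab}\,h(x)h(y)\big)\,dx\,dy\,d\Pi .
\end{align*}
In $\mathcal A_4$ the derivatives of $\Psi$ are evaluated at $(x-y,(u+\theta h)(x),(u+\theta h)(y))$.

As $n\to\infty$, the term $\mathcal A_1$ increases to $\mathcal O(u)$. The function $c_k|G_k|$ is symmetric in $(\xi,\zeta)$ and is bounded by the integrand of $r_k$. Schur's test therefore gives
\[
|\mathcal A_2|\le\sum_kQ_kr_k\int_J|\widehat\chi_k|^2\,d\xi\le r\,V_J(u).
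\]
From \eqref{eq:Psi} we get
\[
|\mathcal A_3|\le C|J|\Theta\int\mathbf 1_J(u)\,\nu|\nabla u|^2\,dx,\qquad
|\mathcal A_4|\le C|J|\Theta\,N_J(u).
\]

\smallskip
\emph{Step 4: the dissipation.} Choose a continuous $\psi$ with $\mathbf 1_J\le\psi\le\mathbf 1_{J^*}$. Define $\beta$ by $\beta''=\psi$ and $\beta(0)=\beta'(0)=0$. Then $0\le\beta(a)\le2|J||a|$, and $\beta(a)=0$ for $|a|\le\dist(0,J^*)$. Formula \eqref{eq:ito} for $\int\beta(u)\,dx$ yields
\[
\E\int_0^T\!\!\int\mathbf 1_J(u)\,\nu|\nabla u|^2\,dx\,dt\le2|J|\,Z_J(u_0)+\E\int_0^TN_J(u)\,dt .
\]
We insert this in Step 3, use \eqref{eq:Fbound} at the times $0$ and $T$, and let $n\to\infty$. This proves \eqref{eq:twopoint} for regular problems.

\smallskip
\emph{Step 5: passage to the limit.} Along an approximating sequence, $\Theta$ converges to the value associated with $f$. So does $r$, because replacing $f$ by $f_N$ changes $r_k$ by at most $C|J|\,|k|\max_J|f_N'-f'|/c_k$, which tends to zero uniformly in $k$. On $L^1$, the functionals $\mathcal O$ and $V_J$ are bounded and continuous, $N_J$ is bounded and upper semicontinuous, and $Z_J$ is upper semicontinuous. Proposition~\ref{prop:flow}(a) then gives \eqref{eq:twopoint} for smooth data. Density and nonexpansiveness give it for all data.
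\end{proof}

We first apply the theorem on the dyadic intervals.

\begin{prop}[Moments]\label{prop:moments}
Assume \ref{A1}, \ref{A3} and \ref{A4}. Let $p\ge2$ and $a>1-p$, and suppose that $\gamma_J\le CR^a$ for all dyadic intervals; by \ref{A3}, one may always take $a=2$. Then, for all $u_0\in X_m\cap L^{p+a}$ and $T>0$,
\begin{equation}\label{eq:moments}
\E\int_0^T\|u(t)\|_p^p\,dt\le C\big(T+\|u_0\|_{p+a}^{p+a}\big),
\end{equation}
where $C$ is independent of $\nu$, $T$ and $u_0$.
\end{prop}

\begin{proof}
By mollification and Fatou's lemma we may take $u_0$ smooth. The left side of \eqref{eq:moments} is then finite, by Proposition~\ref{prop:flow}(d). Let $R_0$ be a power of $2$. All sums below run over the powers $R\ge R_0$ of $2$. Put
\[
\mathcal G(w)=\sum_RR^p\Big(|\{w\ge2R\}|\,|\{w\le R\}|+|\{w\le-2R\}|\,|\{w\ge-R\}|\Big).
\]
We claim that
\begin{equation}\label{eq:poincare}
\|w\|_p^p\le C_p\big(\mathcal G(w)+R_0^p+|m|^p\big)\qquad(w\in X_m),
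\end{equation}
with $C_p$ independent of $R_0$. Let $M$ be a median of $w$. By symmetry we may assume $M\ge0$. Set
\[
E=\{w\le-2R_0\}\cup\{w\ge\max(2R_0,4M)\}.
\]
For $x\in E$, choose a power $R\ge R_0$ of $2$ with $|w(x)|/4<R\le|w(x)|/2$. If $w(x)<0$, then $w(x)\le-2R$ and $|\{w\ge-R\}|\ge1/2$. If $w(x)>0$, then $w(x)\ge2R$ and $R\ge M$, so $|\{w\le R\}|\ge1/2$. Hence $\int_E|w|^p\le2\cdot4^p\,\mathcal G(w)$. Outside $E$ we have $|w|\le\max(2R_0,4M)$. Finally, the constraint on the mean gives
\[
M\le2\int w^+=2m+2\int w^-\le2|m|+4R_0+2\Big(\int_E|w|^p\Big)^{1/p}.
\]
This proves \eqref{eq:poincare}.

Now apply Theorem~\ref{thm:twopoint} with $J=[R,2R]$, the norm from \ref{A3}, $\varrho\equiv1$, $\eps\le1$ and $\lambda=\eps\kappa_J$. Then $\eps\|k\|\ge\lambda$ for every $k\ne0$, so \eqref{eq:rk} bounds $r$. Also $\Theta\le\gamma_J/(\eps^2R)$. Since $\int\varphi\ge R/2$, we have
\[
\mathcal O(w)\ge\frac{R^2}{4}\,|\{w\ge2R\}|\,|\{w\le R\}|,\qquad V_J(w)\le R\,|\{|w|\ge R\}|.
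\]
Dividing \eqref{eq:twopoint} by $R^2/4$, we obtain
\begin{align*}
\E\int_0^T|\{u\ge2R\}|\,|\{u\le R\}|\,dt
&\le4\big(\omega_J(2\sqrt\eps)+\sqrt\eps\big)\,\E\int_0^T|\{|u|\ge R\}|\,dt\\
&\quad+\frac{C\gamma_J}{\eps^2R^2}\,\E\int_0^TN_J(u)\,dt+\frac{C\gamma_J}{\eps^2R}\int_{\{|u_0|\ge R/2\}}|u_0|\,dx .
\end{align*}
The interval $-[R,2R]$ gives the corresponding bound for $|\{u\le-2R\}|\,|\{u\ge-R\}|$.

Let $\eta\in(0,1)$. By \ref{A3} we can choose first $\eps$ and then $R_0$ so that the first two coefficients on the right are at most $\eta$ for all $R\ge R_0$. Multiply by $R^p$ and sum. We have $\sum_RR^p|\{|w|\ge R/2\}|\le C\|w\|_p^p$, and therefore
\[
\sum_RR^pN_{\pm[R,2R]}(w)\le C\int\|h\|_\infty^2\|w+\theta h\|_p^p\,d\Pi\le C\big(1+\|w\|_p^p\big).
\]
Since $p+a-1>0$, the initial terms sum to at most $C\eps^{-2}\|u_0\|_{p+a}^{p+a}$. Thus
\[
\E\int_0^T\mathcal G(u)\,dt\le C\eta\,\E\int_0^T\big(1+\|u\|_p^p\big)\,dt+C\eps^{-2}\|u_0\|_{p+a}^{p+a},
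\]
with $C$ independent of $\eta$. For $\eta$ small, \eqref{eq:poincare} allows us to absorb the term containing $\|u\|_p^p$, and \eqref{eq:moments} follows.
\end{proof}

The second application uses one fixed interval and a concentrated $\varrho$. For $M>0$, let $\mathcal K_M$ be the set of all measures
\[
\bar\mu=\frac1T\int_0^T\operatorname{Law}(S^\nu_{0,t}u_0)\,dt\qquad\text{such that}\qquad\int\|w\|_2^2\,\bar\mu(dw)\le M .
\]
Here $T\ge1$, $\nu\in[0,1]$, and $u_0$ is a random element of $X_m$, independent of the increments of $L$ after time $0$, with $\E\|u_0\|_1\le M$.

\begin{prop}[Compactness]\label{prop:compact}
Under \ref{A1}, \ref{A2} and \ref{A4}, the set $\mathcal K_M$ is relatively compact for $W_1$.
\end{prop}

\begin{proof}
Let $\varrho_\delta$ be a standard even mollifier, and put $\ell_\delta(w)=\iint\varrho_\delta(x-y)|w(x)-w(y)|\,dx\,dy$. Apply Theorem~\ref{thm:twopoint} with $\varrho=\varrho_\delta$, $J=[-2B,2B]$ and the Euclidean norm. Since $\rho'=1$ on $[-B,B]$ and $\rho$ is nondecreasing,
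\[
\ell_\delta(w)\le\sqrt{2\mathcal O(w)}+2\|w\|_2^2/B .
\]
We have $V_J\le|J|$, $N_J\le C$ and $Z_J\le\|\cdot\|_1$. Conditioning on $u_0$, we find for $\bar\mu\in\mathcal K_M$ that
\[
\int\mathcal O\,d\bar\mu\le r|J|+C|J|\Theta\,(1+|J|M).
\]
For $|k|\ge\lambda/\eps$ we use \eqref{eq:rk}. For the other $k$ we use $r_k\le|J|$ and $1-\widehat{(\varrho_\delta)}_k\le C\delta^2|k|^2$. This gives
\[
r\le2|J|\big(\omega_J(2\sqrt\eps)+\sqrt\eps\big)+C|J|\,(\delta\lambda/\eps)^2 .
\]
Choose $B$ large, then $\eps$ small, then $\lambda$ large (so that $\Theta$ is small), and finally $\delta$ small. We conclude that $\sup_{\bar\mu\in\mathcal K_M}\int\ell_\delta\,d\bar\mu\to0$ as $\delta\to0$.

Pick $\delta_j$ for which this supremum is at most $4^{-j}$. Since $\|w-\varrho_\delta*w\|_1\le\ell_\delta(w)$, the set
\[
\big\{w:\|w\|_2\le A,\ \ell_{\delta_j}(w)\le A2^{-j}\text{ for all }j\ge1\big\}
\]
is totally bounded in $L^1$. Its complement has $\bar\mu$-measure at most $M/A^2+1/A$. So $\mathcal K_M$ is tight, and the bound on second moments gives relative compactness for $W_1$.
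\end{proof}

The last application concerns the unforced equation. Decay of periodic solutions is well known (see \cite{CF}), but it follows at once from our estimate.

\begin{lem}\label{lem:decay}
Assume \ref{A1} and \ref{A2}. Let $\bar u$ solve \eqref{eq:main} with $L=0$ and a smooth datum in $X_m$. Then $\|\bar u(t)-m\|_1\to0$ as $t\to\infty$.
\end{lem}

\begin{proof}
By the maximum principle, $|\bar u|\le B$ for some $B$. Take $J=[-2B,2B]$, the Euclidean norm, $\varrho\equiv1$ and $\lambda=\eps$. Then $\mathcal O(\bar u)=\|\bar u-m\|_2^2$ and $N_J=0$. By \eqref{eq:twopoint} and \eqref{eq:rk},
\[
\limsup_{T\to\infty}\frac1T\int_0^T\|\bar u-m\|_2^2\,dt\le|J|^2\big(\omega_J(2\sqrt\eps)+\sqrt\eps\big).
\]
The right side tends to zero with $\eps$. The constant $m$ is a solution, so $\|\bar u(t)-m\|_1$ is nonincreasing, and the claim follows.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

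We abbreviate $S^\nu_t=S^\nu_{0,t}$, and write $m$ also for the constant function. For $w\in X_m$ let
\[
D(\nu,t,w)=\E\|S^\nu_tw-S^\nu_tm\|_1 .
\]
By Proposition~\ref{prop:flow}, $D$ is continuous in $\nu$, nonincreasing in $t$, $1$-Lipschitz in $w$, and at most $\|w-m\|_1$. The proof consists of three lemmas about $D$, followed by the construction of $U_\nu$.

\begin{lem}\label{lem:quiet}
For $\nu\in[0,1]$, $w,w'\in X_m$ and $\eta>0$, there is an integer $T$ such that
\[
\PP\big(\|S^\nu_Tw-S^\nu_Tw'\|_1\le\eta\big)>0 .
\]
\end{lem}

\begin{proof}
By nonexpansiveness we may assume that $w$ and $w'$ are smooth. Let $\bar u,\bar u'$ be the unforced solutions with these data. By Lemma~\ref{lem:decay}, there is an integer $T$ such that $\|\bar u(T)-\bar u'(T)\|_1\le\eta/2$.

Take an approximating sequence, and let $u_N$ and $\bar u_N$ be the forced and unforced regular solutions with datum $w$. The maximum principle gives $\|\bar u_N\|_\infty\le\|w\|_\infty$. Contraction and translation invariance give the BV bound $\|\nabla\bar u_N\|_1\le C\|\nabla w\|_1$. The function $\bar u_N+L$ solves the forced regular equation with the extra source
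\[
e_N=\big(f_N'(\bar u_N+L)-f_N'(\bar u_N)\big)\cdot\nabla\bar u_N+f_N'(\bar u_N+L)\cdot\nabla L-\nu_N\Delta L .
\]
Consider the event $\Omega_\delta=\{\sup_{[0,T]}\|L\|_{C^2}\le\delta\}$ with $\delta\le1$. On it, $f_N'$ and $f_N''$ are evaluated only on a fixed bounded interval, so $\|e_N\|_1\le C_w\delta$ uniformly in $N$. By \eqref{eq:contraction},
\[
\|u_N(T)-\bar u_N(T)\|_1\le(C_wT+1)\,\delta\qquad\text{on }\Omega_\delta .
\]
Let $N\to\infty$, and argue in the same way for $w'$. For small $\delta$ we obtain $\|S^\nu_Tw-S^\nu_Tw'\|_1\le\eta$ almost surely on $\Omega_\delta$. This event has positive probability by \ref{A5}.
\end{proof}

\begin{lem}\label{lem:sync}
For every $\nu\in[0,1]$ and $w\in X_m$, we have $D(\nu,t,w)\to0$ as $t\to\infty$.
\end{lem}

\begin{proof}
We may take $w$ smooth. The pair $(S^\nu_tw,S^\nu_tm)$ is a Feller Markov process on $X_m\times X_m$. By Proposition~\ref{prop:moments}, the marginals of its time-averaged laws over $[0,T]$, $T\ge1$, lie in some $\mathcal K_M$. By Proposition~\ref{prop:compact} and the Krylov--Bogoliubov argument, these laws converge in $W_1$, along a sequence $T\to\infty$, to an invariant measure $\Gamma$ of the pair. Since $D$ is monotone in $t$,
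\[
\lim_{t\to\infty}D(\nu,t,w)=\int\|v-v'\|_1\,\Gamma(dv,dv').
\]
For every integer $T\ge1$ we have $\|S^\nu_Tv-S^\nu_Tv'\|_1\le\|v-v'\|_1$, and both sides have the same finite integral with respect to $\Gamma\otimes\PP$. Hence, for $\Gamma$-almost every $(v,v')$, equality holds almost surely for all integers $T\ge1$. By Lemma~\ref{lem:quiet} this forces $v=v'$. So the limit is zero.
\end{proof}

\begin{lem}\label{lem:dini}
If $\mathcal C$ is a $W_1$-compact set of probability measures on $X_m$, then
\[
\lim_{t\to\infty}\ \sup_{\nu\in[0,1],\ \mu\in\mathcal C}\int D(\nu,t,w)\,\mu(dw)=0 .
\]
\end{lem}

\begin{proof}
The integral is $1$-Lipschitz in $\mu$, and it is continuous in $\nu$ by dominated convergence. It is thus continuous on the compact set $[0,1]\times\mathcal C$. By Lemma~\ref{lem:sync} it decreases to zero as $t\to\infty$. Dini's theorem gives uniform convergence.
\end{proof}

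\subsection*{Existence and moments}
By Proposition~\ref{prop:moments}, the time-averaged laws of $S^\nu_tm$ over $[0,T]$, $T\ge1$, lie in a set $\mathcal K_M$ with $M$ independent of $\nu$. The Krylov--Bogoliubov argument gives an invariant measure $\mu_\nu$ in the closure of $\mathcal K_M$. The moment bounds in (i) follow from \eqref{eq:moments} and the lower semicontinuity of $\|\cdot\|_p$ on $L^1$. By Lemma~\ref{lem:dini},
\[
\alpha(t):=\sup_{\nu\in[0,1]}\int D(\nu,t,w)\,\mu_\nu(dw)\ \downarrow\ 0\qquad\text{as }t\to\infty .
\]

\subsection*{The global solution}
Let $w$ have law $\mu_\nu$ and be independent of $L$, enlarging $\Omega$ if necessary. For $s'\le s\le t$, the variable $S^\nu_{s',s}w$ has law $\mu_\nu$ and is independent of $S^\nu_{s,t}$. Therefore
\begin{equation}\label{eq:pullback}
\E\|S^\nu_{s,t}m-S^\nu_{s',t}w\|_1\le\alpha(t-s).
\end{equation}
Using \eqref{eq:pullback} also with $s$ replaced by $s'$, we get $\E\|S^\nu_{s,t}m-S^\nu_{s',t}m\|_1\le2\alpha(t-s)$. Hence the limit $U_\nu(t)=\lim_{s\to-\infty}S^\nu_{s,t}m$ exists in $L^1(\Omega\times\T^d)$, and
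\begin{equation}\label{eq:U}
\E\|S^\nu_{s,t}m-U_\nu(t)\|_1\le2\alpha(t-s).
\end{equation}
The variable $U_\nu(t)$ depends only on the increments of $L$ before time $t$. By \eqref{eq:pullback} it is also the limit of $S^\nu_{s,t}w$, so it has law $\mu_\nu$. The flow property passes to the limit by nonexpansiveness. Thus $U_\nu$ is a tight global solution. For $u_0\in X_m$,
\[
\E\|S^\nu_{s,t}u_0-U_\nu(t)\|_1\le D(\nu,t-s,u_0)+2\alpha(t-s),
\]
and Lemma~\ref{lem:dini} with $\mathcal C=\{\delta_{u_0}\}$ gives \eqref{eq:attract}.

\subsection*{Uniqueness}
By \eqref{eq:attract}, the law of $S^\nu_tu_0$ converges weakly to $\mu_\nu$ for every $u_0\in X_m$. So $\mu_\nu$ is the only invariant measure.

Let $U'$ be any tight global solution and let $\eta>0$. Choose a compact set $K\subset X_m$ with $\PP(U'(s)\notin K)\le\eta$ for all $s$, and a finite $\eta$-net $w_1,\dots,w_n$ of $K$. On the event $\{U'(s)\in K\}$,
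\[
\|U'(t)-U_\nu(t)\|_1\le\eta+\max_j\|S^\nu_{s,t}w_j-U_\nu(t)\|_1 .
\]
The maximum tends to zero in probability as $s\to-\infty$. As $\eta$ is arbitrary, $U'(t)=U_\nu(t)$ almost surely. This completes the proof of (i) and (ii).

\subsection*{The inviscid limit}
By \eqref{eq:U}, the map $\nu\mapsto U_\nu(t)$ is a uniform limit of the continuous maps $\nu\mapsto S^\nu_{s,t}m$. This proves (iii).

\subsection*{Uniformity in the datum}
Suppose that $\gamma_J\le C/R$. By density it suffices to obtain a bound that is uniform over $u_0\in X_m\cap L^2$. Put $u(t)=S^\nu_tu_0$ and $y(t)=\E\|u(t)\|_2^2$. Apply Proposition~\ref{prop:moments} with $p=3$ and $a=-1$. With the Markov property and Jensen's inequality, it gives
\[
\int_s^{s+T}y(t)^{3/2}\,dt\le C_1\big(T+y(s)\big)\qquad(s\ge0,\ T>0).
\]
Set $A=2^{5/2}C_1$ and $M_0=A^{2/3}$. Suppose that $y(s)\le M$ with $M\ge M_0$, and take $T=AM^{-1/2}$. Then there is $s'\in[s,s+T]$ with
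\[
y(s')^{3/2}\le C_1+C_1M^{3/2}/A\le(M/2)^{3/2}.
\]
We iterate, starting from any $M=2^jM_0\ge y(0)$. This produces a time
\[
s_0\le T_0:=A\sum_{j\ge0}(2^jM_0)^{-1/2}\qquad\text{with}\qquad y(s_0)\le M_0 .
\]
The bound $T_0$ depends neither on $u_0$ nor on $\nu$. By Proposition~\ref{prop:flow}(d), the measure $\bar\mu=\int_{s_0}^{s_0+1}\operatorname{Law}(u(s))\,ds$ lies in a set $\mathcal K_{M'}$, with $M'$ independent of $u_0$ and $\nu$.

For $t\ge T_0+1$, compare $u(t)$ and $U_\nu(t)$ with $S^\nu_{s,t}m$, and average over $s\in[s_0,s_0+1]$. By \eqref{eq:U},
\[
\E\|u(t)-U_\nu(t)\|_1\le\int D(\nu,t-T_0-1,w)\,\bar\mu(dw)+2\alpha(t-T_0-1).
\]
The right side tends to zero uniformly, by Proposition~\ref{prop:compact} and Lemma~\ref{lem:dini}. Since the increments of $L$ are stationary, this proves (iv). \qed

\section{Proof of the Main Corollary}\label{sec:cor}

\emph{Part (a).} Let $\ell$ be the degree of $f$. Assumptions \ref{A1} and \ref{A2} hold because $\tau+n\cdot f'$ is a nonconstant polynomial for $n\ne0$. On $J=\pm[R,2R]$ we use the norm
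\[
\|n\|=R\Big(\frac1{|J|}\int_J|n\cdot f''(\xi)|^2\,d\xi\Big)^{1/2}.
\]
For a polynomial $P$ of degree at most $\ell$, we have
\begin{gather*}
\max_J|P|\le C\Big(\frac1{|J|}\int_J|P|^2\Big)^{1/2},\qquad
|J|\max_J|P'|\le C\max_J|P|,\\
\big|\{\xi\in J:|P(\xi)|\le r\max_J|P|\}\big|\le Cr^{1/\ell}|J|\quad(P\ne0),
\end{gather*}
with $C=C(\ell)$. The first two follow from the equivalence of norms in finite dimension and scaling. The third is Remez's inequality.

The first inequality, with $P=n\cdot f''$, gives $R\max_J\|f''\|_*\le C$. The second, with $P=\tau+n\cdot f'$, gives $\|n\|\le C\max_J|P|$. The third then gives $\omega_J(r)\le Cr^{1/\ell}$.

Finally, by linear independence, the coefficient vector of $n\cdot f''$ has length at least $c>0$ when $|n|=1$. Since $R\ge1$, the same holds for the polynomial $s\mapsto n\cdot f''(\pm Rs)$. Its norm in $L^2(1,2)$ is therefore bounded below, which means that $\kappa_J\ge c'R$. Thus $\gamma_J\le C/R$, and both \ref{A3} and the hypothesis of (iv) hold.

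\smallskip
\emph{Part (b).} Assumptions \ref{A1} and \ref{A2} are immediate. On $J=\pm[R,2R]$ take $\|n\|=R|n|$. Cover $[-rR,rR]$ by intervals of unit length and apply \eqref{eq:DV} to each. This gives $\omega_J(r)\le C(r+1/R)$. Moreover $\gamma_J=(1+\max_J|f''|)/R=o(R^2)$. So \ref{A3} holds.

\smallskip
\emph{Part (c).} Write $k\cdot f(u)=cu+c_0$. For smooth data, testing the equation with $e^{-2\pi ik\cdot x}$ gives
\[
\widehat u_k(t)=e^{-2\pi ict}\,\widehat u_k(0)+Y_t,\qquad Y_t=\int_0^te^{-2\pi ic(t-s)}\,d\widehat L_k(s).
\]
This identity extends to all $u_0\in L^1$ by density. If there were an invariant measure, the family $(Y_t)_{t\ge0}$ would be tight. However, $\E|Y_t|^2=bt$ with $b>0$, and $\E|Y_t|^4\le Ct^2$ for $t\ge1$. By the Paley--Zygmund inequality, $\PP(|Y_t|^2\ge bt/2)$ is bounded below for $t\ge1$. This is a contradiction. \qed

\section{Appendix}\label{sec:app}

We prove Proposition~\ref{prop:flow}. The main step is a continuous dependence estimate, which adapts the one in \cite{KMV} to additive noise and to fluxes of polynomial growth. We take $s=0$.

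For a regular problem, $z=u-L$ solves
\[
\partial_tz=\nu\Delta z-\dv f(z+L)+\nu\Delta L,
\]
and $L$ is c\`adl\`ag in $C^3$. For each path, Duhamel's formula and a fixed point argument give a unique solution $z\in C([0,T];C^2)$, Lipschitz in time with values in $C^0$. It is global, because the bounded derivatives of $f$ give linear estimates successively in $C^0$, $C^1$ and $C^2$. It is adapted, and it conserves the mean.

Suppose that $w$ solves the same equation as $u$, with an extra source $e$. The noise cancels in $u-w$, which solves a linear parabolic equation in divergence form. Hence
\begin{equation}\label{eq:contraction}
\|u(t)-w(t)\|_1\le\|u(0)-w(0)\|_1+\int_0^t\|e\|_1\,ds .
\end{equation}
Next apply It\^o's formula to $\int|u|^p\,dx$. The flux term integrates to zero and the viscous term is nonpositive. After stopping, Gronwall's lemma and Fatou's lemma give, for $p\ge2$ and $t\le T$,
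\begin{equation}\label{eq:energy}
\E\|u(t)\|_p^p\le C_{p,T}\big(1+\|u_0\|_p^p\big),\qquad
\E\|u(t)\|_2^2+2\nu\,\E\int_0^t\|\nabla u\|_2^2\,ds\le\|u_0\|_2^2+Ct .
\end{equation}
The constants do not depend on the flux.

\begin{lem}\label{lem:contdep}
Let $u$ and $v$ solve regular problems with the same smooth datum $u_0$, viscosities $\nu,\nu'\in(0,1]$, and fluxes $f,g$ satisfying the bound in \ref{A1}. Put $\mathfrak d=\sup_\xi|f'(\xi)-g'(\xi)|/(1+|\xi|)^{q+1}$. Then, for $t\le T$ and $0<\delta<1/4$,
\[
\E\|u(t)-v(t)\|_1\le C\Big(\delta^{1/2}+\frac{\mathfrak d}{\delta}+\frac{(\sqrt\nu-\sqrt{\nu'})^2}{\delta^2}\Big),
\]
where $C$ depends only on $d$, $T$, $u_0$, the law of $L$ and the constants in \ref{A1}.
\end{lem}

\begin{proof}
Let $\beta$ be smooth, even and convex, with $|a|-\eps\le\beta(a)\le|a|$, $\beta''\le C/\eps$, and $\beta'(a)=\operatorname{sign}a$ for $|a|\ge\eps$. Apply \eqref{eq:ito} to
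\[
\Phi(u,v)=\iint\varrho_\delta(x-y)\,\beta\big(u(x)-v(y)\big)\,dx\,dy .
\]
The noise term involves $h$ only through $(h(x)-h(y))^2$, so it is at most $C\delta^2/\eps$.

After integration by parts, the flux terms equal
\[
\iint\nabla\varrho_\delta(x-y)\cdot\int_{v(y)}^{u(x)}\Big(\beta'(\xi-v(y))f'(\xi)+\beta'(\xi-u(x))g'(\xi)\Big)d\xi\,dx\,dy .
\]
The two values of $\beta'$ sum to zero unless $\xi$ is within $\eps$ of an endpoint. The inner integral is therefore at most $C(\eps+\mathfrak d)(1+|u(x)|+|v(y)|)^{q+2}$ in absolute value. By \eqref{eq:energy}, the flux terms contribute at most $C(\eps+\mathfrak d)/\delta$ in expectation.

The viscous terms equal
\[
(\nu+\nu')\iint\Delta\varrho_\delta\,\beta-\iint\varrho_\delta\,\beta''\big(\nu|\nabla u(x)|^2+\nu'|\nabla v(y)|^2\big).
\]
Two integrations by parts give $\iint\varrho_\delta\,\beta''\,\nabla u(x)\cdot\nabla v(y)=\iint\Delta\varrho_\delta\,\beta$. Completing the square as in \cite{KMV}, we bound the viscous terms by $(\sqrt\nu-\sqrt{\nu'})^2\iint\Delta\varrho_\delta\,\beta$. In expectation this is at most $C(\sqrt\nu-\sqrt{\nu'})^2/\delta^2$.

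Initially $\Phi\le C\delta$. With $\eps=\delta^{3/2}$, we obtain the stated bound for
\[
\E\iint\varrho_\delta(x-y)\,|u(t,x)-v(t,y)|\,dx\,dy .
\]
The same bound applied to the pair $(v,v)$ gives $\E\iint\varrho_\delta(x-y)|v(t,x)-v(t,y)|\,dx\,dy\le C\delta^{1/2}$. The triangle inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
For two terms of an approximating sequence, $\mathfrak d$ tends to zero as both indices tend to infinity. This follows from the local uniform convergence and the uniform growth bound. By Lemma~\ref{lem:contdep}, for smooth $u_0$ the regular solutions form a Cauchy sequence in $C([0,T];L^1(\Omega\times\T^d))$. The limit does not depend on the approximating sequence, and it is continuous in $\nu$, uniformly for $t\le T$.

By \eqref{eq:contraction}, the limit is almost surely nonexpansive on a countable dense set of smooth data. It therefore extends to a random nonexpansive map on $L^1$. This gives (a) and (c). The regular solution maps, extended to $L^1$ in the same way, are nonexpansive and converge in probability at each point. They thus converge in probability along any sequence of random points that converges in probability. Hence the flow property passes to the limit, as do the other properties in (b). Finally, (d) follows from \eqref{eq:energy}, mollification of the datum and Fatou's lemma.
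\end{proof}

\end{document}
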